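\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\sm}{\wedge}
\newcommand{\BPn}[1]{BP\langle #1\rangle}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title[The cells of a type $n$ complex]{A finite complex of type $n$ has cells in exponentially many dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how small a $p$--local finite spectrum of type $n$ can be. At every prime, we show that its mod $p$ homology is nonzero in at least $\min(2,\sqrt p)^n$ different degrees. For $p\geq 5$ this is best possible, and we show that the complexes with exactly $2^n$ cells have Brown--Peterson homology of the form $BP_*/(y_0,\dots,y_{n-1})$. For $p=2$ and $p=3$ we expect $2^n$ to be the correct bound too, but we do not prove this.

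The method is to compare different chromatic heights. We show that the width of a type $n$ complex bounds the order of the $v_h$--torsion in its $h$th connective Morava $K$--theory, by one and the same number for all $h<n$. As a result, the permitted distance between consecutive cells shrinks by a factor of $p$ each time the type of the skeleton below them drops by one.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$. By a \emph{complex} we mean a noncontractible $p$--local finite spectrum. A complex $X$ has \emph{type $n$} if the Morava $K$--theory $K(h)_*(X)$ is zero for $h<n$ and nonzero for $h=n$, where $K(0)=H\Q$. We write $H_*$ for mod $p$ homology. The least number of cells needed to build $X$ is $\dim H_*(X)$.

The following facts are basic in chromatic homotopy theory.
\begin{enumerate}
\item The rank of $K(h)_*(X)$ is a nondecreasing function of $h$, and equals $\dim H_*(X)$ for large $h$ \cite{Rav84}. Thus every complex has a type.
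\item Complexes of every type exist \cite{Mitchell}.
\item There are complexes of type $n$ with $2^n$ cells: start with the sphere, and take cofibers of $v_h$--self maps for $h=0,\dots,n-1$ \cite{HS}. These are the generalized Moore spectra.
\end{enumerate}

It is natural to ask whether one can do with fewer cells than in (3). This is the chromatic counterpart of the total rank problems of commutative algebra and transformation groups. Our results on it are stated in \S\ref{count sec}, and the inequalities behind them in \S\ref{torsion sec}.

\subsection{Results about the number of cells}\label{count sec}

Let
\[ D(X)=\{d \mid H_d(X)\neq 0\}, \qquad \nu(X)=|D(X)|. \]
Thus $\nu(X)$ counts the dimensions in which $X$ must have a cell, and $\nu(X)\leq\dim H_*(X)$.

\begin{thm}\label{main thm}
If $X$ is a complex of type at least $n$, then
\[ \nu(X)\geq
\begin{cases}
2^{n/2} & \text{if } p=2,\\
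3^{n/2} & \text{if } p=3,\\
2^{n} & \text{if } p\geq 5.
\end{cases} \]
\end{thm}

By (3), the last bound cannot be improved. The first two fall short of what we expect.

\begin{conj}\label{main conj}
At every prime, a complex $X$ of type at least $n$ satisfies $\nu(X)\geq 2^n$.
\end{conj}

When the bound is sharp, we can also describe the complexes with the fewest cells. Let $I_n=(p,v_1,\dots,v_{n-1})\subset BP_*$.

\begin{thm}\label{rigid thm}
Let $p\geq 5$, and let $X$ be a complex of type at least $n$ with $\dim H_*(X)=2^n$. Then, up to suspension,
\[ BP_*(X)\cong BP_*/(y_0,\dots,y_{n-1}), \]
where $y_0,\dots,y_{n-1}$ is a regular sequence generating an ideal with radical $I_n$. If $n\geq 1$, then $X$ is the cofiber of a map between two complexes of type at least $n-1$, each with $2^{n-1}$ cells.
\end{thm}

Theorem \ref{main thm} also says something about fixed points. By \cite{BHNNNS}, if $C$ is a cyclic $p$--group and $Z$ is a finite based $C$--CW complex with $\widetilde K(n)_*(Z)=0$ for some $n\geq 1$, then $\widetilde K(n-1)_*(Z^C)=0$. Together with (1), this gives the following.

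\begin{cor}
In this situation, the reduced mod $p$ homology of $Z^C$ is either zero, or nonzero in at least $\min(2,\sqrt p)^n$ degrees.
\end{cor}

\subsection{Results about torsion and gaps}\label{torsion sec}

Let $k(h)$ be connective Morava $K$--theory, with $k(0)=H\Z_{(p)}$ and $v_0=p$. Put
\[ d_h=|v_h|=2p^h-2, \qquad \sigma_n=\sum_{h=0}^{n-1}(d_h+1). \]
The \emph{width} of a complex $X$ is $w(X)=\max D(X)-\min D(X)$.

\begin{thm}\label{torsion thm}
Let $X$ be a complex of type at least $n\geq 2$, and let $a$ be an integer with $a\,d_{n-1}>w(X)-\sigma_n$. Then $a\geq 1$, and
\[ v_h^a\cdot k(h)_*(X)=0 \quad\text{for all } 0\leq h\leq n-1. \]
\end{thm}

For $h\geq 1$, a direct count of degrees gives an exponent of about $w(X)/d_h$. The point of the theorem is that $d_h$ can be replaced by the much larger number $d_{n-1}$.

Give $X$ a minimal cell structure, with one cell for each element of a basis of $H_*(X)$, and let $X^{c}$ be its $c$--skeleton. A \emph{gap} of $X$ is a pair $c<c'$ of consecutive elements of $D(X)$. Its \emph{length} is $c'-c$, and its \emph{height} is the type of $X^c$.

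\begin{thm}\label{gap thm}
Let $X$ be a complex of type at least $n\geq 1$. Then $w(X)\geq\sigma_n$, and every gap of height $h\leq n-1$ has length at most
\[ \frac{w(X)}{p^{\,n-1-h}}. \]
\end{thm}

Theorem \ref{main thm} comes from playing two observations against each other. Cutting $X$ at its gaps of height at least $h$ produces complexes of type at least $h$, so a complex with small $\nu(X)$ has few gaps of large height. But the lengths of all the gaps add up to $w(X)$, and gaps of small height are short.

\subsection{Comparison with earlier work}

The only general lower bounds we know of in the literature are linear in $n$. They come from the fact that $BP_*(X)$ has projective dimension at least $n$; see \cite{JW} for this circle of ideas. We have not found Conjecture \ref{main conj} in print.

Its algebraic model is the conjecture that a finite free complex with nonzero finite length homology, over a regular local ring of dimension $n$, has rank at least $2^n$. See Carlsson \cite{Carlsson} and Avramov, Buchweitz and Iyengar \cite{ABI}. Walker \cite{Walker} proved this for resolutions of modules when $2$ is invertible. Iyengar and Walker \cite{IW} then showed that it is false for general complexes when $n\geq 8$ and the residue characteristic is not $2$. Recently VandeBogert \cite{VdB} proved it for regular rings of characteristic $2$, using the Tate construction on a tensor square.

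These theorems do not apply directly to spectra, as $BP\sm X$ need not come from a differential graded $BP_*$--module with the same number of cells. Theorem \ref{main thm} also differs from them in two ways. First, it excludes complexes as small as those of Iyengar and Walker at all $p\geq 5$. Second, it counts degrees, and the algebraic analogue of this is false: the Koszul complex on $n$ variables of equal degree has generators in only $n+1$ degrees.

Theorem \ref{torsion thm} belongs with the results in which information at one height controls lower heights. These include Ravenel's inequality (1), and the chromatic Floyd inequality of Kuhn and Lloyd \cite{KL} for fixed points of cyclic groups. Our proof uses maps $\BPn{m}\to\Sigma^?k(h)$ taking $v_m^a$ to $v_h^a$. For $m=1$ and $h=0$, such maps go back to Adams' integrality theorem for the Chern character \cite{Adams}. In general they are what one would expect from the splitting of the $C_p$--Tate spectrum of $\BPn{m}$ conjectured in \cite{DJKMW}. We do not assume that conjecture, and construct the maps by a standard kind of $Q_h$--homology calculation; compare Lellmann \cite{Lellmann}.

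\section{The proofs of Theorems \ref{main thm} and \ref{rigid thm}}\label{counting sec}

In this section we assume Theorem \ref{gap thm}. It is proved in \S\ref{torsion proof sec}, independently of what is done here.

\subsection{Cutting a complex at its gaps}

Suppose that $X$ has type at least $n$, and let $0\leq j\leq n$. Let $c_1<\dots<c_{b-1}$ be the lower ends of the gaps of height at least $j$. Each term of the filtration
\[ *\subset X^{c_1}\subset\dots\subset X^{c_{b-1}}\subset X \]
is $K(h)$--acyclic for all $h<j$. So the $b$ successive quotients are complexes of type at least $j$. We call them the \emph{$j$--blocks} of $X$. As the cell structure is minimal, $D(X)$ is the disjoint union of the sets $D(Y)$, where $Y$ runs over the $j$--blocks.

For $i\geq 0$, let $b_i$ be one more than the number of gaps of height at least $n-1-i$. Thus $b_i$ is the number of $(n-1-i)$--blocks if $i\leq n-1$, and $b_i=\nu(X)$ if $i\geq n-1$.

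\begin{lem}\label{sum lem}
Suppose that $X$ has type at least $n\geq 1$, and has no gap of height at least $n$. Then
\[ \sum_{i\geq 0}\frac{b_i-1}{p^i}\ \geq\ \frac{p}{p-1}. \]
\end{lem}

\begin{proof}
Write $w=w(X)$. By Theorem \ref{gap thm}, $w>0$, and a gap of height $n-1-l$ has length at most
\[ w\,p^{-l}=w\,\frac{p-1}{p}\sum_{i\geq l}p^{-i}. \]
Add this over all the gaps. Their lengths sum to $w$, and on the right the term $p^{-i}$ occurs $b_i-1$ times.
\end{proof}

\subsection{Proof of Theorem \ref{main thm}}

Let $\theta=\min(2,\sqrt p)$. We show that $\nu(X)\geq\theta^n$ by induction on $n$, the case $n=0$ being clear.

Let $n\geq 1$, and suppose that $X$ has type at least $n$ and $\nu(X)<\theta^n$. Replacing $X$ by one of its $n$--blocks, we may assume that $X$ has no gap of height at least $n$.

For $i\leq n-1$, the inductive hypothesis applies to each $(n-1-i)$--block, and gives $b_i\,\theta^{n-1-i}\leq\nu(X)$. For $i\geq n$ we have $b_i=\nu(X)$. In both cases,
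\begin{equation}\label{b bound}
b_i<\theta^{\,i+1}.
\end{equation}
We check that this contradicts Lemma \ref{sum lem}, using that the $b_i$ are integers.

If $p\geq 5$, then $b_i\leq 2^{i+1}-1$, and so
\[ \sum_{i\geq 0}\frac{b_i-1}{p^i}\leq\frac{2p}{p-2}-\frac{2p}{p-1}
=\frac{2}{p-2}\cdot\frac{p}{p-1}<\frac{p}{p-1}. \]

If $p=3$, then \eqref{b bound} shows that $b_0,\dots,b_5$ are at most $1,2,5,8,15,26$ respectively. Thus
\begin{align*}
\sum_{i\geq 0}\frac{b_i-1}{3^i}
&\leq\frac13+\frac49+\frac7{27}+\frac{14}{81}+\frac{25}{243}+\sum_{i\geq 6}3^{(1-i)/2}\\
&=\frac{319}{243}+\frac{\sqrt3+1}{18}\ <\ 1.32+0.16\ <\ \frac32.
\end{align*}

If $p=2$, then $b_0,\dots,b_5$ are at most $1,1,2,3,5,7$ respectively. Thus
\begin{align*}
\sum_{i\geq 0}\frac{b_i-1}{2^i}
&\leq\frac14+\frac28+\frac4{16}+\frac6{32}+\sum_{i\geq 6}2^{(1-i)/2}\\
&=\frac{15}{16}+\frac{\sqrt2+1}{4}\ <\ 2.
\end{align*}
In each case we have the desired contradiction. \qed

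\subsection{Proof of Theorem \ref{rigid thm}}

We will use that $v_h^{-1}BP$ has the same Bousfield class as $K(0)\vee\dots\vee K(h)$ \cite[Theorem 2.1]{Rav84}. Thus
\begin{equation}\label{acyclic eq}
v_h^{-1}BP\sm Y\simeq * \quad\text{if $Y$ has type at least $n$ and $h<n$.}
\end{equation}
We also need a little commutative algebra.

\begin{lem}\label{unmixed lem}
Let $J\subset BP_*$ be a proper ideal which is generated by $n$ elements, and whose radical contains $I_n$. Then its radical is $I_n$, and $v_n$ is a nonzerodivisor on $BP_*/J$.
\end{lem}

\begin{proof}
Choose $N\geq n$ so that the generators lie in $R=\Z_{(p)}[v_1,\dots,v_N]$. As $BP_*$ is free over $R$, it suffices to prove the same statement in $R$. By Krull's theorem, a prime minimal over $J$ has height at most $n$. It contains the prime $I_n$, of height $n$, and so equals $I_n$. Since $R$ is Cohen--Macaulay, $J$ is unmixed, and so is $I_n$--primary.
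\end{proof}

We prove the theorem by induction on $n$. If $n=0$, then $X$ is a sphere. Let $n\geq 1$. Applying Theorem \ref{main thm} to the blocks of $X$, we see that $X$ has no gap of height at least $n$, and that $b_i\leq 2^{i+1}$ for all $i$. If $b_0$ were $1$, we would have
\[ \sum_{i\geq 0}\frac{b_i-1}{p^i}\leq\frac{4}{p-2}-\frac{1}{p-1}
=\frac{3p-2}{p(p-2)}\cdot\frac{p}{p-1}<\frac{p}{p-1}, \]
contrary to Lemma \ref{sum lem}. So there is a gap $c<c'$ of height $n-1$.

Let $A=X^c$ and $A'=\Sigma^{-1}(X/X^c)$, so that $X$ is the cofiber of a map $f\colon A'\to A$. Both $A$ and $A'$ have type at least $n-1$. By Theorem \ref{main thm} each has at least $2^{n-1}$ cells, and so each has exactly that many. By induction, $BP_*(A)\cong BP_*/J$ and $BP_*(A')\cong BP_*/J'$ up to suspension, where $J$ and $J'$ are generated by regular sequences of length $n-1$ and have radical $I_{n-1}$.

By Lemma \ref{unmixed lem}, $v_{n-1}$ acts injectively on both modules. By \eqref{acyclic eq}, $f_*$ becomes an isomorphism once $v_{n-1}$ is inverted. So $f_*$ is injective. Also $J=J'$, as these ideals are the annihilators of the two localized modules. Thus $f_*$ is multiplication by a nonzerodivisor $y_{n-1}$ on $BP_*/J$, and $BP_*(X)\cong BP_*/(J,y_{n-1})$. This module is nonzero, and \eqref{acyclic eq} and Lemma \ref{unmixed lem} show that the radical of $(J,y_{n-1})$ is $I_n$. \qed

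\section{The spectra $\BPn{m}$ and $k(h)$: background material}

We take $BP$, $\BPn{m}$ and $k(h)$ to be the usual quotients of $MU_{(p)}$ by regular sequences, formed in $MU_{(p)}$--modules \cite[Chapter V]{EKMM}. In particular, they are $BP$--module spectra up to homotopy. With $\BPn{-1}=H\F_p$, there are cofiber sequences
\begin{gather}
\Sigma^{d_m}\BPn{m}\xrightarrow{v_m}\BPn{m}\longrightarrow\BPn{m-1},\label{BP cofiber}\\
\Sigma^{d_h}k(h)\xrightarrow{v_h}k(h)\longrightarrow H\F_p.\label{k cofiber}
\end{gather}
Each $k(h)$ admits the structure of an $A_\infty$ $MU_{(p)}$--algebra \cite[\S3]{Angeltveit}, and we fix one.

\subsection{A vanishing range for $\BPn{n-1}_*(Y)$}

The next lemma is standard, but we need the exact constant.

\begin{lem}\label{vanishing lem}
If $Y$ is a complex of type at least $n$, then
\[ \BPn{n-1}_i(Y)=0 \quad\text{for } i>\max D(Y)-\sigma_n. \]
In particular, $w(Y)\geq\sigma_n$.
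\end{lem}

\begin{proof}
Let $0\leq j\leq n-1$. Induction over the cells shows that $\BPn{j}_*(Y)$ is finitely generated over the noetherian ring $\Z_{(p)}[v_1,\dots,v_j]$. For $h\leq j$, the spectrum $v_h^{-1}\BPn{j}$ is a module spectrum over $v_h^{-1}BP$, and so $v_h^{-1}\BPn{j}_*(Y)=0$ by \eqref{acyclic eq}. It follows that $\BPn{j}_*(Y)$ is a finite $p$--group. It is nonzero in degree $\min D(Y)$.

For $-1\leq j\leq n-1$, let $t_j$ be the top degree in which $\BPn{j}_*(Y)$ is nonzero, so that $t_{-1}=\max D(Y)$. If $j\geq 0$, some nonzero class of degree $t_j$ is killed by $v_j$. By \eqref{BP cofiber}, it is the boundary of a class in $\BPn{j-1}_*(Y)$, and so $t_{j-1}\geq t_j+d_j+1$. Adding these inequalities gives
\[ \min D(Y)\leq t_{n-1}\leq\max D(Y)-\sigma_n. \qedhere \]
\end{proof}

\subsection{The $Q_h$--homology of $\BPn{m}$}\label{Q sec}

Let $\bar\xi_i$ and $\bar\tau_i$ be the conjugates of Milnor's generators of the dual Steenrod algebra $\mathcal A_*$, with $\bar\xi_0=1$. When $p=2$, read $\bar\xi_i$ as $\zeta_i^2$ and $\bar\tau_i$ as $\zeta_{i+1}$, where the $\zeta_i$ are the conjugate Milnor generators. At all primes, the coproduct satisfies
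\begin{equation}\label{coproduct}
\psi(\bar\tau_i)=1\otimes\bar\tau_i+\sum_{j=0}^{i}\bar\tau_j\otimes\bar\xi_{i-j}^{\,p^j}.
\end{equation}
The maps $BP\to\BPn{m}\to H\F_p$ are injective in homology. They identify $H_*(BP)$ with $P=\F_p[\bar\xi_1,\bar\xi_2,\dots]$, and $H_*(\BPn{m})$ with the free $P$--module on the squarefree monomials in the $\bar\tau_i$ with $i>m$ \cite{Wilson}.

The Milnor primitive $Q_h$ acts on these comodules as a derivation. It is zero on $P$, and \eqref{coproduct} shows that $Q_h\bar\tau_i=\pm\bar\xi_{i-h}^{\,p^h}$ for $i\geq h$. So, if $h\leq m$, then $(H_*(\BPn{m}),Q_h)$ is the Koszul complex of a regular sequence in $P$. This proves the following.

\begin{lem}\label{Q lem}
If $0\leq h\leq m$, the $Q_h$--homology of $H_*(\BPn{m})$ is
\[ P\big/\big(\bar\xi_i^{\,p^h}\ \big|\ i>m-h\big). \]
It is concentrated in even degrees, and every power of $\bar\xi_{m-h}$ is nonzero in it.
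\end{lem}

The Adams spectral sequence for $\pi_*(BP)$ has $E_2=E_\infty=\F_p[q_0,q_1,\dots]$, where $q_m$ has filtration $1$ and detects $v_m$ \cite[\S3.1]{RavBook}. Up to a unit, $q_m$ is represented in the cobar complex of $P$ by
\begin{equation}\label{cocycle}
\sum_{j=0}^{m}\bar\tau_j\otimes\bar\xi_{m-j}^{\,p^j}.
\end{equation}
Indeed, this is a cocycle by \eqref{coproduct}, and the change of rings isomorphism takes it to $[\bar\tau_m]$.

\section{Results about $k(h)_*(X)$ when $X$ has type at least $n$}\label{torsion proof sec}

\subsection{Operations that lower the height}

\begin{prop}\label{operation prop}
Let $0\leq h\leq m$ and $a\geq 1$. There is a map of spectra
\[ \phi\colon\BPn{m}\longrightarrow\Sigma^{a(d_m-d_h)}k(h) \]
such that $\phi_*(v_m^a)=v_h^a$ on homotopy groups.
\end{prop}

\begin{proof}
Let $N=\pi_*(k(h)\sm\BPn{m})$, and let $y\in N$ be the Hurewicz image of $v_m^a$. By change of rings, the Adams spectral sequence for $N$ has
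\[ E_2=\Ext_{E(Q_h)}(\F_p,H_*(\BPn{m})), \]
where $E(Q_h)$ is the exterior algebra on $Q_h$. This is a module over $\Ext_{E(Q_h)}(\F_p,\F_p)=\F_p[q_h]$. The map $v_h$ in \eqref{k cofiber} has Adams filtration $1$ and induces multiplication by $q_h$, so the differentials are $q_h$--linear.

We first check that the spectral sequence collapses. For $s\geq 1$, the filtration $s$ part of $E_2$ is $q_h^s$ times the $Q_h$--homology of $H_*(\BPn{m})$. So $q_h$ acts injectively in positive filtration, and, by Lemma \ref{Q lem}, all classes of positive filtration have even total degree. The source of a shortest nonzero differential would then have odd total degree, and so would be killed by $q_h$. Its target would not be killed by $q_h$, which is impossible.

Next we locate $y$. It is the image of $v_m^a$ under $BP\to k(h)\sm\BPn{m}$. On $E_2$--terms, this map induces the composite
\[ \Ext_{\mathcal A_*}(\F_p,P)\longrightarrow\Ext_{E(Q_h)}(\F_p,P)=P[q_h]\longrightarrow E_2. \]
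The first arrow is a ring map, and by \eqref{cocycle} it takes $q_m$ to a unit multiple of $q_h\bar\xi_{m-h}^{\,p^h}$. So $y$ has filtration at least $a$, and its class in filtration $a$ is a unit multiple of $q_h^a\,\bar\xi_{m-h}^{\,ap^h}$. By Lemma \ref{Q lem}, this class and all of its $q_h$--multiples are nonzero. Therefore $v_h^ly$ has Adams filtration exactly $a+l$, for every $l\geq 0$.

Let $T\subset N$ be the submodule of elements killed by a power of $v_h$. If we had $y\in v_h^{a+1}N+T$, then $v_h^ly$ would have filtration greater than $a+l$ for large $l$. So the image of $y$ in $N/T$ is not divisible by $v_h^{a+1}$.

The graded module $N/T$ is torsion free, bounded below, and of finite type. It is thus free over $k(h)_*$, which is $\F_p[v_h]$ or $\Z_{(p)}$. In a homogeneous basis, some coordinate of $y$ is a unit times $v_h^b$ with $b\leq a$. A multiple of this coordinate function is a homogeneous $k(h)_*$--linear map $\lambda\colon N\to k(h)_*$ with $\lambda(y)=v_h^a$.

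Finally, $k(h)_*$ has graded global dimension $1$. The universal coefficient spectral sequence \cite[Theorem IV.4.1]{EKMM} therefore shows that $\lambda$ is induced by a $k(h)$--module map from $k(h)\sm\BPn{m}$ to a suspension of $k(h)$. Let $\phi$ be its restriction along $\BPn{m}\to k(h)\sm\BPn{m}$.
\end{proof}

\subsection{Proof of Theorem \ref{torsion thm}}

By Lemma \ref{vanishing lem}, $w(X)\geq\sigma_n$, and so $a\geq 1$.

Let $X^\vee$ be the Spanier--Whitehead dual of $X$, let $W=X^\vee\sm X$, and let $\iota\colon S^0\to W$ be adjoint to the identity of $X$. Then $W$ has type at least $n$, and $\max D(W)=w(X)$. By Lemma \ref{vanishing lem} and the choice of $a$, the class
\[ v_{n-1}^a\sm\iota\in\pi_{ad_{n-1}}(\BPn{n-1}\sm W) \]
is zero. Apply $\phi\sm 1_W$, where $\phi$ is the map of Proposition \ref{operation prop} for $m=n-1$. We find that $v_h^a\sm\iota$ is zero in $\pi_*(k(h)\sm W)$.

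By adjunction, $v_h^a\sm 1_X\colon\Sigma^{ad_h}X\to k(h)\sm X$ is null. So is its extension to a $k(h)$--module map $\Sigma^{ad_h}k(h)\sm X\to k(h)\sm X$, and this extension is multiplication by $v_h^a$. \qed

\subsection{Proof of Theorem \ref{gap thm}}

Write $w=w(X)$. The inequality $w\geq\sigma_n$ is part of Lemma \ref{vanishing lem}. Let $c<c'$ be a gap of height $h\leq n-1$.

By \eqref{k cofiber}, $k(h)_*(X^c)/v_h$ embeds in $H_*(X^c)$. So the finitely generated $k(h)_*$--module $k(h)_*(X^c)$ is generated in degrees at most $c$. As $K(h)_*(X^c)\neq 0$, there is a class $z\in k(h)_e(X^c)$, with $e\leq c$, that is not killed by any power of $v_h$.

The cells of $X/X^c$ have dimension at least $c'$, and so
\begin{equation}\label{injective eq}
k(h)_i(X^c)\longrightarrow k(h)_i(X)\quad\text{is injective for } i<c'-1.
\end{equation}

Suppose that $h=0$. Since $X$ is rationally acyclic, some nonzero multiple of $z$ maps to zero in $k(0)_e(X)$. By \eqref{injective eq}, $c'-1\leq e\leq c$, so the gap has length $1$. This is at most $w/p^{n-1}$, because $w\geq\sigma_n\geq 2p^{n-1}-1\geq p^{n-1}$.

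Now suppose that $h\geq 1$, so that $n\geq 2$. Let $a$ be the least integer with $a\,d_{n-1}>w-\sigma_n$. Then
\[ a\,d_{n-1}\leq w-\sigma_n+d_{n-1}=w-(1+\sigma_{n-1}). \]
By Theorem \ref{torsion thm}, the nonzero class $v_h^az$ maps to zero in $k(h)_*(X)$. By \eqref{injective eq}, $c'-1\leq e+a\,d_h$, and so $c'-c\leq a\,d_h+1$. We have $p^{n-1-h}d_h\leq d_{n-1}$, and also $p^{n-1-h}\leq p^{n-2}\leq 1+\sigma_{n-1}$. Therefore
\[ p^{n-1-h}(c'-c)\leq a\,d_{n-1}+(1+\sigma_{n-1})\leq w, \]
as required. \qed

\section{Towards the conjecture}

Conjecture \ref{main conj} remains open at $p=2$ and $p=3$. The argument of \S\ref{counting sec} with $\theta=2$ needs $2/(p-2)<1$, and so at $p=3$ it misses by a factor of $2$. It does restrict the shape of a first counterexample at that prime.

\begin{prop}
Let $p=3$, and suppose that Conjecture \ref{main conj} holds for all smaller values of $n$. If $X$ has type at least $n$ and $\nu(X)<2^n$, then the greatest height of a gap of $X$ is $n-2$, $n-3$, or $n-4$.
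\end{prop}

\begin{proof}
A gap of height at least $n-1$ would give two $(n-1)$--blocks, and then $\nu(X)\geq 2^n$. So there is no such gap. As in \eqref{b bound}, $b_i\leq 2^{i+1}-1$ for all $i$. If there were no gap of height at least $n-4$, then $b_0=\dots=b_3=1$, and so
\[ \sum_{i\geq 0}\frac{b_i-1}{3^i}\leq\sum_{i\geq 4}\frac{2^{i+1}-2}{3^i}=\frac{31}{27}<\frac32, \]
contrary to Lemma \ref{sum lem}.
\end{proof}

Theorem \ref{gap thm} compares the width of $X$ with the length of one gap at a time, and ignores the widths of the blocks on either side of that gap. We expect that a proof of the conjecture at the two remaining primes will have to take these into account.

\end{document}
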